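\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\BB}{\mathbb B}
\newcommand{\KK}{\mathcal K}
\newcommand{\NN}{\mathcal N}
\newcommand{\FF}{\mathcal F}
\newcommand{\gain}{\mathfrak g}
\newcommand{\ls}{\lesssim_*}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Analyticity of branch sets]{Analyticity of branch sets away from codimension three: two-valued harmonic functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The branch set of a two-valued $C^{1,\mu}$ harmonic function on an $n$-dimensional domain is known to be countably $(n-2)$-rectifiable. We show that, outside a relatively closed set of Hausdorff dimension at most $n-3$, it is a real analytic submanifold along which the frequency is locally constant. The bound is optimal and confirms, for this class of functions, a conjecture of Krummel. The same conclusion follows for the whole free boundary in the Signorini problem. The main step is a unique continuation theorem for the splitting of a branch set of high frequency.
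\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $u=\{u_1,u_2\}$ be a $C^{1,\mu}$ function from an open set $\Omega\subset\R^n$, $n\ge3$, to the unordered pairs of points of $\R^m$. Its \emph{branch set} $\mathcal B_u$ consists of the points near which it does not split into two $C^1$ functions. It is \emph{harmonic} if near every other point it splits into two harmonic functions. We write $v=\{\pm(u_1-u_2)/2\}$ for the symmetric part of $u$, and $\NN_v$ for Almgren's frequency of $v$. This paper gives the optimal bound on the dimension of the set where $\mathcal B_u$ is not analytic or $\NN_v|_{\mathcal B_u}$ jumps.

We first recall what is known. Simon and Wickramasekera \cite{SW} proved that $\dim_{\mathcal H}\mathcal B_u\le n-2$. Krummel and Wickramasekera \cite{KW} proved that $\mathcal B_u$ is countably $(n-2)$-rectifiable and that $v$ has a unique blow-up at $\mathcal H^{n-2}$-a.e.\ branch point. They also treated Dirichlet energy minimizers, for which see further \cite{KW17,DMSV}. Krummel \cite{Kr} showed that $\mathcal B_u$ is analytic wherever the frequency is locally constant along it, hence on a relatively open dense set. He conjectured that the complement of that set is $\mathcal H^{n-2}$-null, or even of dimension at most $n-3$. Li, Parise and Zhang \cite{LPZ} recently proved analyticity at points of minimal frequency for $\mathbb Z_2$-harmonic spinors, and asked the same two questions in their setting. For metrics that are only smooth, the exceptional set can be a Cantor set \cite{CH}.

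\medskip\noindent{\bf Theorem A.} \emph{Let $u$ be a two-valued $C^{1,\mu}$ harmonic function on $\Omega\subset\R^n$. There is a relatively closed set $\mathcal J_u\subset\mathcal B_u$ with
\[\dim_{\mathcal H}\mathcal J_u\le n-3\]
such that $\mathcal B_u\setminus\mathcal J_u$ is an embedded real analytic $(n-2)$-dimensional submanifold, on which $\NN_v$ is locally constant with values in $\{3/2,5/2,\dots\}$.}

\medskip
The bound cannot be lowered. The frequency of $\{\pm x_3\re(x_1+ix_2)^{3/2}\}$ jumps on an $(n-3)$-plane. Taubes and Wu \cite{TW} give an example in $\R^3$ branched along four rays, and its product with $\R^{n-3}$ has a branch set which is not a manifold along an $(n-3)$-plane.

The exceptional set in the asymptotic expansion of \cite[Theorem B]{KW} shrinks accordingly, and the error term improves.

\medskip\noindent{\bf Theorem B.} \emph{Let $Z\in\mathcal B_u\setminus\mathcal J_u$ and $\alpha=\NN_v(Z)$. There are a rotation $Q$ and $c\in\C^m\setminus\{0\}$ such that
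\[v(Z+QX)=\bigl\{\pm\bigl(\re(c(x_1+ix_2)^\alpha)+O(|X|^{\alpha+1})\bigr)\bigr\}.\]
The branch points of integer frequency form a set of dimension at most $n-3$.}

\medskip
A solution of the Signorini problem in $B_1\subset\R^n$ is a function $U$, even in $x_n$ and harmonic off $\{x_n=0\}$, with $U\ge0$, $\partial_n^+U\le0$ and $U\partial_n^+U=0$ on $\{x_n=0\}$. Its free boundary is the boundary of $\{U=0\}$ in that hyperplane. The free boundary is analytic near points of frequency $3/2$ \cite{KPS}, and it is rectifiable \cite{KW,FoS}. Franceschini and Serra \cite{FS} obtained an expansion of $U$, and a $C^{1,1}$-type regularity statement, outside a set of dimension $n-3$.

\medskip\noindent{\bf Theorem C.} \emph{Outside a relatively closed set of dimension at most $n-3$, the free boundary of a solution of the Signorini problem in $B_1\subset\R^n$ is a real analytic $(n-2)$-dimensional submanifold with locally constant frequency. The free boundary points of odd integer frequency form a set of dimension at most $n-3$.}

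\medskip
The last bound is attained, by an example of Fern\'andez-Real \cite{FR}.

\medskip\noindent{\bf Remark.} We do not treat Dirichlet energy minimizers, the other class in \cite{KW}. Lemma~\ref{liou} fails for them, as $\{\pm(z^3+1)^{1/2}\}$ shows. Nor do we prove that $\mathcal H^{n-3}(\mathcal J_u)$ is locally finite.

\medskip\noindent{\bf A brief outline of the method.} Suppose $v$ is close to $\re z^\alpha$. We approximate it by a harmonic function attached to an analytic submanifold $\Gamma$. The coefficients $a(y)$ of order less than $\alpha$ of this function along $\Gamma$ measure how much the branch set splits. The approximation error is smaller than $a$, by a power if $\alpha\notin\mathbb Z$ but only by a logarithm if $\alpha\in\mathbb Z$. The function $a$ is analytic and nearly vanishes at points of frequency at least $\alpha$. If such points form a set of dimension greater than $n-3$, the splitting therefore vanishes to infinite order at one of them.

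It remains to prove that the splitting then vanishes identically. For this we continue $a$ to complex discs of almost the full radius of the ball, and compare different radii by Cauchy's formula. For integer $\alpha$ the discs must be complexified geodesics of $\Gamma$, and a Carleman estimate is also needed.

Several ingredients are borrowed. The role of $\Gamma$ is that of Almgren's center manifold, or of the Ansatz in \cite{FZ}. Gaining decay from an abundance of good singular points goes back to Simon \cite{Si}; see also \cite{KW,FiS,FS}. Section~\ref{sec:pairs} combines complex scaling with the parameter trick for analyticity (\cite{An}, and \cite{KRS} for thin obstacles). The truncated Newtonian kernel is a standard tool in unique continuation \cite{JK}.

\section{Preliminaries: frequency and a Liouville theorem}

Put $k=n-2$ and write $X=(x,y)\in\R^2\times\R^k$, $z=x_1+ix_2=re^{i\vartheta}$. Real balls are denoted by $B$ and complex balls by $\BB$. We fix $\alpha\in\{3/2,2,5/2,\dots\}$ and set $\varphi=\re z^\alpha$. ``Half-integer'' means $\alpha\notin\mathbb Z$.

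Until the proofs of Theorems A--C, $v=\{\pm v_1\}$ is a non-zero, \emph{real-valued}, symmetric $C^{1,\mu}$ harmonic function on a connected domain. We put
\[|v|=|v_1|,\qquad \omega(v,V)=\bigl||v|-|V|\bigr|,\qquad \KK=\{v=0,\ Dv=0\}.\]
We use the following facts from \cite{SW} and \cite[Sections 2, 3]{KW}.
\begin{enumerate}
\item[(F1)] The $C^{1,1/2}$ norm of $v$ is locally bounded by its $L^2$ norm. The class is closed under local $C^1$ convergence, and $\dim_{\mathcal H}\KK\le n-2$.
\item[(F2)] The function $N(X,\rho)=\rho\int_{B_\rho(X)}|Dv|^2/\int_{\partial B_\rho(X)}|v|^2$ is non-decreasing in $\rho$, and is constant only if $v$ is homogeneous about $X$. Its limit $\NN_v(X)$ is the order of vanishing, and is upper semicontinuous in $(v,X)$.
\item[(F3)] Blow-ups are non-zero and homogeneous. The points of maximal frequency of a blow-up form a subspace along which it is invariant. Outside a set of dimension at most $n-3$, each point of $\KK$ has a blow-up which is a \emph{cylinder}, that is, a rotated multiple of $\{\pm\varphi\}$ for some $\alpha$.
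\end{enumerate}

Constants $C,c$ may depend on $n$, $\alpha$ and on parameters already fixed. They are \emph{absolute} if they depend only on $n,\alpha$. We often use the two-constants theorem for subharmonic functions. We also use that, for a homogeneous polynomial $p$ of degree $j$, a real unit vector $e$, $\lambda\in\C$ and $P\in\C^n$,
\begin{equation}\label{poly}
|p(\lambda e+P)|\le(|\lambda|+2|P|)^j\sup\nolimits_{S^{n-1}}|p|.
\end{equation}
This follows from Banach's theorem that $p$ and its polarization have the same norm.

\begin{lemma}\label{split}
Let $V$ be harmonic in $B_\rho$, with $|V|\le C\rho^\alpha$ and $|DV|\ge c\rho^{\alpha-1}$. If $\omega(v,V)\le M$ and $M\rho^{-\alpha}$ is small, then $v=\{\pm(V+w)\}$ in $B_{\rho/2}$, where $w$ is harmonic and $|w|+\rho|Dw|\le CM$.
\end{lemma}
\begin{proof}
Take $\rho=1$. By (F1) the representation holds in $B_{3/4}$ with $w$ small in $C^1$. At each point either $|w|\le M$ or $|2V+w|\le M$. Since $|D(2V+w)|\ge c$, each point of $B_{2/3}$ is within $CM$ of a point where the second inequality fails. Hence $|w|\le CM$ in $B_{2/3}$.
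\end{proof}

\begin{lemma}\label{liou}
If $v$ is defined on $\R^n$ and $\omega(v,\varphi)$ is bounded, then $v=\{\pm(\varphi+t)\}$ for a constant $t$, and $t=0$ if $\alpha\notin\mathbb Z$.
\end{lemma}
\begin{proof}
For $r\ge C$ we have $v=\{\pm(\varphi+w)\}$ with $|w|+r|Dw|\le C$. For $r\le C$, $|Dv|$ is bounded. The function $|D_yv|$ is continuous, vanishes on $\KK$ and is subharmonic off $\KK$, so it is subharmonic. Its averages over large balls tend to zero. Thus $v$ is independent of $y$.

In the same way $|x\cdot Dv-\alpha v|$ is a bounded subharmonic function on $\R^2$, hence constant. If the constant is zero, $v$ is homogeneous and equals $\{\pm\varphi\}$. Otherwise $\KK=\emptyset$. Then $v$ splits, $\alpha$ is an integer, and $w$ extends to a bounded entire harmonic function.
\end{proof}

\section{Harmonic functions branched along a smooth submanifold}\label{sec:pairs}

A \emph{pair} $(\gamma,V)$ consists of a smooth graph $\Gamma=\{x=\gamma(y)\}$ with $|D\gamma|$ small, and a harmonic function $V$ off $\Gamma$ which has locally finite energy and changes sign around $\Gamma$. We put $\tilde V(x,y)=V(x+\gamma(y),y)$. Functions that change sign around the axis satisfy, on every circle,
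\begin{equation}\label{hardy}
\int r^{-2}|U|^2\,d\vartheta\le4\int|D_xU|^2\,d\vartheta .
\end{equation}
The next lemma is well known (cf.\ \cite{Do}).

\begin{lemma}\label{smooth}
The function $r^{-1/2}\tilde V$ is smooth in $(r,\vartheta,y)$ up to $r=0$, with interior bounds in terms of $\|V\|_{L^2}$ and the derivatives of $\gamma$. We write $\tilde V\sim\sum_{\nu=1/2,3/2,\dots}r^\nu a_\nu(\vartheta,y)$.
\end{lemma}
\begin{proof}
Let $U(x,y)=V(\gamma(y)+m(y)x,y)$ with $m=(I+D\gamma D\gamma^T)^{1/2}$. It suffices to treat $U$. It solves $\Delta_xU=PU$, where $P$ has coefficients polynomial in $x$ and lowers homogeneity in $x$ by at most one. Difference quotients give $D_y^jU\in H^1_{\rm loc}$. Then \eqref{hardy}, Sobolev embedding in $y$ and interior estimates give $r^iD_x^iD_y^jU=O(1)$.

Let $\sigma>0$ with $\sigma\notin\frac12+\mathbb Z$. By Fourier series in $\vartheta$, a bounded sign-changing solution of $\Delta_xU=O(r^{\sigma-2})$ equals $\sum_{\nu<\sigma}\re(A_\nu z^\nu)+O(r^\sigma)$. Consider the span of the functions $A(y)z^p\bar z^j$ and their conjugates, with $p\in\frac12+\mathbb Z$ and $j\ge0$ an integer. It is preserved by $P$, and $\Delta_x$ maps it onto itself. Induction on $\sigma$ now gives a complete expansion of $U$ and its derivatives in such terms, without logarithms.
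\end{proof}

For a unit vector $e\in\R^k$ let
\[\mathcal D_R(e)=\bigl\{y+i\tau e:\ |\tau|+|y-(y\cdot e)e|<(R^2-(y\cdot e)^2)^{1/2}\bigr\}\subset\BB_R .\]
We say that a function on $B^k_R$ \emph{extends to $\mathcal D_R$} if, for each $e$, it extends to $\mathcal D_R(e)$ holomorphically on complex lines parallel to $e$, with a uniform bound. Such a function satisfies local bounds $|\partial_e^jf|\le C^{j+1}j!$ for all $e$, so it is real analytic. It is holomorphic on each disc $\{\lambda e:|\lambda|<R\}$ and, by \eqref{poly}, on $\BB_{R/2}$.

\medskip\noindent{\bf Complex deformation.} Fix a small $\eta>0$ and a point $y_0+i\tau e\in\mathcal D_{R-\eta}(e)$. Let $\nabla'$ be the gradient in the $n-1$ directions orthogonal to $e$. By truncating and mollifying a cone in those directions we find $\xi\in C_c^\infty(B_{R-\eta/2})$ such that:
\begin{itemize}
\item $\xi=\tau$ near $(0,y_0)$, and $\xi$ is independent of $x$ near the axis;
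\item $|\nabla'\xi|\le1-c$;
\item $y+t\xi(X)e\in\mathcal D_R(e)$ for $t$ in a neighborhood of the segment $[0,i]$.
\end{itemize}
All bounds depend only on $R$ and $\eta$. Let $L_t$ be the pull-back of $\Delta$ by $X\mapsto X+t\xi e$, and put $J=1+t\partial_e\xi$. The bilinear form of $L_t$ is
\[\int J\Bigl[J^{-2}\partial_eU\partial_eU'+(\nabla'U-tJ^{-1}\partial_eU\,\nabla'\xi)\cdot(\nabla'U'-tJ^{-1}\partial_eU'\,\nabla'\xi)\Bigr].\]
For $t\in[0,i]$ and $U'=\bar U$, its real part is
\begin{equation}\label{coerc}
\int|\nabla'U|^2+|J|^{-2}\bigl(1-|t|^2|\nabla'\xi|^2\bigr)|\partial_eU|^2 .
\end{equation}
So the form is coercive for $t$ near $[0,i]$.

\begin{proposition}\label{linear}
Given $R,\eta$, there is $\eps>0$ with the following property. Let $(\gamma,V)$, $(\gamma',V')$ be pairs with $\tilde V,\tilde V'$ bounded in $L^2(B_R)$. Suppose that $D\gamma,D\gamma'$ extend to $\mathcal D_R$ with bound $\eps$. Then each $a_\nu$ extends to $\mathcal D_{R-\eta}$. If $\sup_{\mathcal D_R}|D\gamma-D\gamma'|+\|\tilde V-\tilde V'\|_{L^2}\le\delta$, then $|a_\nu-a_\nu'|\le C_{\nu,\kappa}\delta^{1-\kappa}$ on $\mathcal D_{R-\eta}$ for every $\kappa>0$.
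\end{proposition}
\begin{proof}
The function $\tilde V$ solves a divergence form equation whose matrix is a polynomial in $D\gamma$, equal to $I$ when $D\gamma=0$. For small real $t$, the function $\tilde V_t=\tilde V(X+t\xi e)$ solves the pulled-back equation in $B_{R-\eta/2}$ with boundary values $\tilde V$. The coefficients are holomorphic in $t$ near $[0,i]$, and coercive by \eqref{coerc}. By the Lax--Milgram lemma and Caccioppoli's inequality, $\tilde V_t$ continues holomorphically in $H^1$, with $\|\tilde V_t-\tilde V'_t\|_{H^1}\le C\delta$.

By \eqref{hardy}, $r^{-1/2}\tilde V_t$ is bounded in $L^2(dr\,d\vartheta\,dy)$ near $(0,y_0)$. For real $t$ it is bounded in every $H^j$, by Lemma~\ref{smooth}. Apply a fixed extension operator, and then the two-constants theorem to each Littlewood--Paley piece. This gives bounds in every $H^j$ for $t$ near $[0,i]$. By interpolation, the difference of the two solutions is $O(\delta^{1-\kappa})$ in every $H^j$. The Taylor coefficients in $r$ are the required continuations of $a_\nu(\vartheta,y_0+t\tau e)$.
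\end{proof}

We also need a supply of graphs $\gamma$ which extend to $\mathcal D_R$. They will be branch sets of frequency $3/2$. Fix $\eta$ and $\bar R$, and work with sign-changing, complex-valued functions on $\{r<2\bar R\}\times(\R/4\bar R\mathbb Z)^k$.

Let $\mathcal Y$ be the space of bounded functions with bounded scale-invariant $C^{0,1/2}$ norms on the balls $B_{r/2}(X)$. Let $\mathcal X$ be the space of triples $\mathbf u=(\gamma,b,w)$ of the following kind. The functions $\gamma\in C^{1,1/2}$ and $b\in C^{0,1/2}$ depend on $y$ and take values in $\C^2$. The function $w$ vanishes for $r=2\bar R$, and its scale-invariant $C^{2,1/2}$ norm on $B_{r/2}(X)$ is $O(r^2)$.

Let $Eb(x,y)$ be the mollification of $b$ at scale $r$ by an even kernel. Let $\chi(r)$ be a cut-off equal to $1$ near $0$ and supported in $\{r<\eta/8\}$. Put $Z_\nu=(\re z^\nu,\im z^\nu)$ and $\psi=\re z^{3/2}$, and define
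\begin{gather*}
p=E(D\gamma)\bigl(I+t\,e\otimes D_y\xi(0,y)\bigr)^{-1},\qquad m=(I+pp^T)^{1/2},\\
\Theta_t[\gamma](X)=\bigl(x+\chi\,(E\gamma+(m-I)x),\ y+t\xi e\bigr),\\
\FF_t(\mathbf u)=\Delta_{\Theta_t[\gamma]}\bigl(\psi+\chi\,Eb\cdot Z_{3/2}+w\bigr).
\end{gather*}
Here $\Delta_\Theta$ is the pull-back of $\Delta$ by $\Theta$. It is rational in the derivatives of $\Theta$, so it makes sense for complex $\Theta$.

\begin{proposition}\label{nonlinear}
The map $\FF_0$ is a diffeomorphism between neighborhoods of $0$ in $\mathcal X$ and in $\mathcal Y$. Suppose $\mathbf u,\mathbf u'$ are small and real, and $\FF_0(\mathbf u)=\FF_0(\mathbf u')=0$ in $B_R$, where $R\le\bar R$. Then $D\gamma$ and $D\gamma'$ extend to $\mathcal D_{R-\eta}$, and $|D\gamma-D\gamma'|\le C\|\mathbf u-\mathbf u'\|_{\mathcal X}$ there.
\end{proposition}
\begin{proof}
We have $D^2\Theta_t=O(r^{-1/2})$ and $D^jEb=O(r^{1/2-j})$ for $j\ge1$. The choice of $m$ makes the coefficient matrix of $D_x^2$ in $\Delta_{\Theta_t}$ equal to $I+O(r^{1/2})$. Since $\Delta_xZ_{3/2}=0$, it follows that $\FF_t(\mathbf u)\in\mathcal Y$, holomorphically in $(t,\mathbf u)$. Also $\FF_t(0)=0$. Differentiating the identity $\Delta_\Theta(\psi\circ\Theta)=0$ off the axis gives
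\[D\FF_t(0)\mathbf u=L_t\bigl(\chi Eb\cdot Z_{3/2}+w-\chi E\gamma\cdot D_x\psi\bigr).\]
This map is injective by \eqref{coerc}, since $\gamma$, $b$ and $w$ can be read off in turn from the behavior at the axis.

For surjectivity, let $f\in\mathcal Y$ and solve $L_tU=f$ in $H^1_0$. Near the axis, $L_t$ is the sum of $\Delta_x$ and an operator in $y$ alone with smooth coefficients. Let $\mathcal P$ be the span of the components of $Z_{1/2}$, $y_jZ_{1/2}$ and $Z_{3/2}$. Then $L_t$ maps $\mathcal P$ to bounded functions. As in Lemma~\ref{smooth}, a solution of $L_tU_0=0$ in a ball centered on the axis has the form $A(y)\cdot Z_{1/2}+A'(y)\cdot Z_{3/2}+O(r^{9/4})$, with $A,A'$ smooth and with scale-invariant bounds.

Let $d(\rho)$ be the root mean square distance from $U$ to $\mathcal P$ on $B_\rho(0,y_1)$, attained at $P_\rho$. Comparing $U-P_\rho$ with its $L_t$-harmonic replacement gives
\[d(\theta\rho)\le C\theta^{9/4}d(\rho)+C_\theta\rho^2\bigl(\|f\|_\infty+\rho^{1/2}\|P_\rho\|\bigr).\]
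Campanato's iteration yields $P_{y_1}\in\mathcal P$ with $|U-P_{y_1}|\le C\|f\||X-(0,y_1)|^2$. Comparing nearby $y_1$, we get $U=A\cdot Z_{1/2}+A'\cdot Z_{3/2}+O(r^2)$ with $A\in C^{1,1/2}$ and $A'\in C^{0,1/2}$. Now $EA-A=O(r^{3/2})$ and $EA'-A'=O(r^{1/2})$. With Schauder estimates off the axis, this shows that $U$ comes from a triple in $\mathcal X$.

Thus for small $f$ the equation $\FF_t(\mathbf u_t)=f$ has a unique small solution. It is holomorphic in $t$ near $[0,i]$ and Lipschitz in $f$. Take $f=\FF_0(\mathbf u)$. For small real $t$ put $\hat\gamma(y)=\gamma(y+t\xi(0,y)e)$ and $T=\Theta_0[\gamma]^{-1}\circ\Theta_t[\hat\gamma]$. The $x$-component of $T$ is $x+O(r^{3/2})$, with the corresponding bounds on derivatives. So composing $\psi+\chi Eb\cdot Z_{3/2}+w$ with $T$ produces a small triple with first entry $\hat\gamma$. The map $T$ is the identity outside $B_R$, so $f\circ T=f$. By uniqueness $\gamma_t=\hat\gamma$. Hence $D\gamma_t(y_0)$ is the required continuation of $D\gamma(y_0+t\tau e)$.
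\end{proof}

\section{Statement of main results}

Fix a small absolute $\eps_0>0$.

\begin{defn}
A \emph{model} for $v$ on $B_1$ consists of the following data.

(I) Let $\alpha\in\mathbb Z$. Then $V$ is a harmonic function on $B_1$ that is holomorphic on $\BB_1$, and $\Gamma=\{x=\gamma(y)\}$ is defined by $\partial_1^{\alpha-1}V=\partial_1^{\alpha-2}\partial_2V=0$. The \emph{coefficients} are $a=(a_\beta)_{|\beta|<\alpha}$, where $a_\beta(y)=D^\beta V(\gamma(y),y)$ has \emph{order} $\nu=|\beta|$. The \emph{flatness} is $\sup_{\BB_1}|D^\alpha(V-\varphi)|$. The \emph{error} is $\|\omega(v,V)\|_{L^2(B_1)}$.

(II) Let $\alpha\notin\mathbb Z$. Then $(\gamma,V)$ is a pair on $B_1$ with $\gamma$ holomorphic on $\BB_1^k$. The \emph{coefficients} are $a=(a_\nu)_{\nu<\alpha}$. The \emph{flatness} is
\[\sup_{\BB_1^k}|D\gamma|+\sup_{|y|\le9/10}\Bigl|r^{-\alpha}\Bigl(\tilde V-\sum_{\nu<\alpha}r^\nu a_\nu\Bigr)-\cos\alpha\vartheta\Bigr| .\]
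The \emph{error} is $\|\omega(v,V)\|_{L^2(B_1)}$ plus the supremum over $|y|\le9/10$ of the modulus of the \emph{moment} $\int_0^{2\pi}a_{\alpha-1}e^{i(\alpha-1)\vartheta}d\vartheta$.

In both cases we require that the flatness and $|\gamma(0)|$ be at most $\eps_0$. The \emph{real size} is the error plus $\sup|a|$ over real $|y|\le9/10$. The \emph{size} is the same, except that in case (I) the supremum is over complex $y$.
\end{defn}

Models on $B_\ell(X)$ are models for $\ell^{-\alpha}v(X+\ell\,\cdot)$ on $B_1$. We let $s(X,\ell)$ be the least real size of a model on $B_\ell(X)$. When finite it is attained, by normal families. Restricting a model to a ball of radius $\theta$ in $B_{9/10}$, centered close enough to $\Gamma$, multiplies error and sizes by at most $\theta^{-C}$ and does not increase the flatness.

A point of $\KK$ is \emph{regular} if, near it, $\KK$ is a real analytic $(n-2)$-dimensional submanifold on which $\NN_v$ is constant. The other points of $\KK$ form a relatively closed set $\mathcal S_v$.

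\begin{theorem}\label{main}
$\dim_{\mathcal H}\mathcal S_v\le n-3$.
\end{theorem}

The proof rests on the next two results. In the first, it is essential that $C_0$ does not depend on $K$ or $A$.

\begin{theorem}\label{prop}
There are absolute constants $C_0,K_0$ such that, for $K\ge K_0$ and $A\ge1$, the following holds when $\eps$ is small and $N$ is large. Suppose $\omega(v,\varphi)\le\eps$ on $B_{30K^2}$. For $|y|\le20K^2$ let $X(y)=(x(y),y)$, with $|x(y)|\le\eps$ and $X(0)=0$. If
\[s(X(y),1)\le e^{-N/A}\ \text{ for }|y|\le20K^2,\qquad s(0,1)\le e^{-C_0N},\]
then $s(X(y),\rho)\le e^{-N}$ for $|y|\le K$ and $1\le\rho\le K$.
\end{theorem}

\begin{theorem}\label{ucp}
Suppose $\rho^{-\alpha}v(\rho\,\cdot)\to\{\pm\varphi\}$ and $s(0,\rho)=O(\rho^p)$ for every $p$, as $\rho\to0$. If $\alpha\notin\mathbb Z$, suppose also that $s(0,\rho)\le\exp(-\rho^{-c})$ for some $c>0$ and all small $\rho$. Then $0$ is regular.
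\end{theorem}

\section{A representation lemma and the improvement of models}

All sizes in this section are small. For a point $X$ in the original coordinates we write $r=|x-\gamma(y)|$.

\begin{lemma}\label{rep}
Given a model on $B_1$ of real size at most $\delta$, the following hold in $B_{1/2}$. We have $\omega(v,V)\le C\delta$ and $\KK\subset\{r\le C\delta^{1/\alpha}\}$. Outside this tube, $v=\{\pm(V+w)\}$ with $|w|\le C\delta$ and $\|w\|_{L^2}\le{\rm error}+C\delta^{1+c}$.
\end{lemma}
\begin{proof}
We claim that for some $\eps>0$ and all $1/2\le\rho\le4/5$,
\begin{equation}\label{halve}
\sup_{B_\rho}\omega\le M\le\eps\ell^{n\alpha}\quad\Longrightarrow\quad\sup_{B_{\rho-\ell}}\omega\le M/2+C\ell^{-n/2}\delta .
\end{equation}
We may assume $\delta\le\eps M$. Put $\tau=M^{1/\alpha}$. Lemma~\ref{split} defines $w$ on $\{r\ge C\tau\}\cap B_{\rho-\ell/4}$, with $|w|\le CM$.

Rescale by $\tau$ about a point $P\in\Gamma\cap B_{\rho-\ell/3}$. As $\eps\to0$, the rescaled $V$ subconverges to a cylinder. By Lemma~\ref{liou}, on $B_{2C\tau}(P)$ the function $v$ is within $o(M)$, in the scaled $C^1$ sense, of $\{\pm(V+t)\}$ for some constant $t$. If $|t|\ge M/10$, then $\alpha\in\mathbb Z$, the ball misses $\KK$, and $w$ extends harmonically across it. Otherwise $\omega$ and $|w|$ are at most $M/8$ there.

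Hence $(|w|-M/4)_+$, extended by zero, is subharmonic in $B_{\rho-\ell/2}$. We have $|w|=\omega$ outside $\{|V|\le CM\}$, a set of measure at most $C\tau$. So this subharmonic function has $L^2$ norm at most $\delta+CM\tau^{1/2}$. The mean value inequality gives \eqref{halve}.

By (F1), $\sup_{B_{4/5}}\omega\to0$ as $\delta\to0$. Apply \eqref{halve} $J=\lceil|\log_2\delta|\rceil$ times, with $\ell_j=c\min(j,J+1-j)^{-2}$. The successive bounds satisfy
\[M_j\le2^{-j}M_0+C\delta\sum_{i\le j}2^{i-j}\ell_i^{-n/2}.\]
So the smallness hypothesis persists, and $M_J\le C\delta$. The other assertions follow from the preceding discussion with $M=C\delta$.
\end{proof}

\begin{lemma}\label{replace}
Let $\alpha\notin\mathbb Z$, and let $\gamma$ be smooth with $|\gamma|+|D\gamma|$ small. Suppose that, in a ball, $\KK\subset\{r\le\tau\}$, $|v|\le C\tau^\alpha$ on $\{r\le4\tau\}$, and $v$ changes sign around the tube. Then on any smaller ball there is a pair $(\gamma,V)$, called the \emph{replacement} of $v$ along $\gamma$, with
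\[\|V-v_1\|_{L^2(\{r>3\tau\})}+\|\omega(v,V)\|_{L^2}\le C\tau^{\alpha+c}.\]
\end{lemma}
\begin{proof}
Let $\chi$ be a cut-off equal to $0$ for $r\le2\tau$ and to $1$ for $r\ge3\tau$. Then $g=\Delta(\chi v_1)$ is $O(\tau^{\alpha-2})$ and is supported in $\{r\le3\tau\}$. Solve $\Delta U=g$ among sign-changing functions in $H_0^1$, and put $V=\chi v_1-U$. Testing with $r^{2c}U$ and using \eqref{hardy} gives, for small $c$,
\[\int r^{2c-2}U^2\le C\int r^{2c+2}g^2\le C\tau^{2\alpha+2c}.\qedhere\]
\end{proof}

Define the \emph{gain} by $\gain(\delta)=1/|\log\delta|$ if $\alpha\in\mathbb Z$, and by $\gain(\delta)=\delta^{c_1}$ otherwise, where $c_1>0$ is small and absolute. We write $F\ls G$ if $|F|\le C_\kappa\gain(\delta)^{-\kappa}G$ for every $\kappa>0$, on a slightly smaller domain. In the half-integer case we apply this to functions with bounded derivatives of all orders, and with $G\ge\delta^C$. By interpolation the estimate then holds for all derivatives as well. In the integer case the estimates of this section hold with ordinary constants.

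For a pair close to $(0,\varphi)$, put $Th=h\cdot D_x(r^\alpha a_\alpha)|_{r=1}$ for $h\in\R^2$. There is a unique $h_V(y)$ such that $a_{\alpha-1}+Th_V$ has zero moment. The \emph{reduced coefficients} $\bar a$ are obtained from $a$ by replacing $a_{\alpha-1}$ with $a_{\alpha-1}+Th_V$.

\begin{lemma}\label{compare}
Let $(\gamma,V)$, $(\gamma',V')$ be pairs close to $(0,\varphi)$, with bounds on all derivatives of $\gamma,\gamma'$, and put $h=\gamma'-\gamma$. Suppose $a\ls\delta$, $|h|\le C\delta^{1/\alpha}$, and $\|V-V'\|_{L^2(\{r>C\delta^{1/\alpha}\})}\le b$, where $\delta^2\le b\le C\delta$. Then each of
\[r^{1/2}(\tilde V'-\tilde V-h\cdot D_x\tilde V),\qquad a'_\nu-a_\nu\ \ (\nu\le\alpha-2),\qquad a'_{\alpha-1}-a_{\alpha-1}-Th\]
is $\ls b+\sup|h|^2$. In particular, if $h\ls\delta$, then $a'\ls\delta$ and $\bar a'-\bar a\ls b$.
\end{lemma}
\begin{proof}
Let $F$ be the first expression. By Lemma~\ref{smooth}, all its derivatives in $(r,\vartheta,y)$ are bounded. Interior estimates and Taylor's formula give $|F|\le C\delta^{-C\kappa}(b+\sup|h|^2)$ for $r\ge\delta^\kappa$. Polynomial extrapolation from $r=\delta^\kappa,\dots,j\delta^\kappa$, with $j\kappa>2$, extends this bound to $r\le\delta^\kappa$. Now take Taylor coefficients in $r$. The terms of $h\cdot D_x\tilde V$ of order less than $\alpha-1$ are $\ls\delta\sup|h|$.
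\end{proof}

\begin{proposition}\label{improve}
There is an absolute $c_0>0$ such that the following hold.

{\rm(a)} Consider two models on $B_1$ with real sizes at most $\delta$ and errors at most $b$. On $B_{c_0}$, their coefficients and their graphs $\gamma$ differ by $\ls b+\gain(\delta)\delta$, with all derivatives. If $\alpha\in\mathbb Z$, so do the functions $V$. The flatnesses of their restrictions to $B_{c_0}$ differ by at most $C\delta^c$.

{\rm(b)} Given a model on $B_1$ of size (respectively real size) at most $\delta$, there is an \emph{improved model} on $B_{c_0}$ of size (respectively real size) $\ls\delta$ and error $\ls\gain(\delta)\delta$. Its flatness exceeds the given one by at most $C\delta^c$.
\end{proposition}

Here the restricted and improved objects are allowed to exceed the bounds $\eps_0$ by a fixed factor. Whenever we iterate, or estimate $s$, the flatness and the offset of the center will be much less than $\eps_0$.

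\begin{proof}
Let $\alpha\in\mathbb Z$. Lemma~\ref{rep} gives $\|V-V'\|_{L^2(B_{1/2})}\le2b+C\delta^{1+c}$. Since $\gamma$ and $a$ depend smoothly on $V$, this proves (a). For (b), cut off $w$ in the tube $\{r\le C\delta^{1/\alpha}\}$, and let $w'$ be the harmonic function in $B_{1/2}$ with the boundary values of $\chi w$. Then $|w'|\le C\delta$. The difference $\chi w-w'$ is $O(\delta)$, is harmonic off the tube, and vanishes on the boundary. Comparison with the Newtonian potential of $\Gamma$ gives
\[|\chi w-w'|\le C\delta\log(C/r)/|\log\delta|.\]
So $V+w'$ is the required model.

Let $\alpha\notin\mathbb Z$. Since $v$ changes sign around the tube, $\KK$ meets each slice $\{y={\rm const}\}$ of it. Hence $|\gamma-\gamma'|\le C\delta^{1/\alpha}$. Taking moments in Lemma~\ref{compare} gives $h\ls b+\delta^{1+c}+\sup|h|^2$, and finitely many iterations remove the last term. Lemma~\ref{compare}, and the two-constants theorem for $Dh$, then give (a).

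For (b), let $V_1$ be the replacement of $v$ along $\gamma$. By Lemma~\ref{compare}, $h_{V_1}\ls\delta$ for real $y$. By Proposition~\ref{linear}, $h_{V_1}$ is holomorphic and bounded on a fixed complex ball, so it is $O(\delta^c)$ on a smaller one. Take the replacement of $v$ along $\gamma+h_{V_1}$. By Lemma~\ref{compare}, its coefficients differ from the reduced coefficients of $V_1$ by $\ls\delta^{1+c}$. In particular its moment is $\ls\delta^{1+c}$.
\end{proof}

\begin{rmk}\label{track}
Consider models of sizes $\delta_j$ on nested balls, each ball lying in the $c_0$-part of the previous one, with ratios of radii $\theta_j$. By (a), the flatness on the $c_0$-parts increases in total by at most $C\sum_j(\theta_j^{-C}\delta_j)^c$. The same holds for real sizes, and for sequences built by improvement and restriction. Points of $\KK$ are admissible centers, by Lemma~\ref{rep}. Finally, if $\omega(v,\varphi)$ is small, comparison with the model $(0,\varphi)$ shows that every model of small real size has small flatness on $B_{c_0}$.
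\end{rmk}

\section{A priori estimates: propagation of smallness for half-integer frequency}\label{sec:half}

For both parities we put $M=\lceil4N/\log K\rceil$, $\delta_0=K^{-C_0M/6}$ and $R_0=1/10$. The hypotheses of Theorem~\ref{prop} give $s(X(y),1)\le e^{-cM}$, with $c=c(K,A)$, and $s(0,1)\le e^{-cM}\delta_0$. It suffices to prove the conclusion with $K^{-M/3}$ in place of $e^{-N}$. We write $o(1)$ for quantities that tend to zero as $\eps\to0$ and $M\to\infty$.

\begin{proof}[Proof of Theorem~\ref{prop} for $\alpha\notin\mathbb Z$]
We choose $\eta$ small in terms of $K$ and $A$, then $\ell\ll\eta$, and then $\eps$ and $M$. Take a $c\ell$-net of points $y_i$. Let $P_i$ be the point above $y_i$ on the graph of a unit-scale model, and let $(\gamma_i,V_i)$ be an optimal model on $B_\ell(P_i)$. For $R_0\le R\le2K^2$ put
\[\delta_R=\max\Bigl(\delta_0,\ \max_{|y_i|\le R}s(P_i,\ell)\Bigr)\le e^{-cM}.\]
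Then $\delta_R=\delta_0$ for $R\le2R_0$. Since $\delta_R\ge e^{-CM}$, the losses in $\ls$ are $e^{o(M)}$.

\smallskip\emph{Step 1: a pair on each ball.} Let $\partial$ be the multiple of $\partial_1^{\alpha-3/2}$ with $\partial\varphi=\psi$. Near the axis, $(\partial V_i)\circ\Theta_0[\gamma_i]$ is $r^{2-\alpha}$ times a smooth function of $(r,\vartheta,y)$. If $|y_i|\le R$, its terms of order less than $3/2$ are $\ls\delta_R$. It is annihilated by $\Delta_{\Theta_0[\gamma_i]}$, whose leading part is $\Delta_x$. So its term of order $3/2$ differs by $\ls\delta_R$ from its projection onto the span of $Z_{3/2}$.

Delete the terms of lower order and this difference. What remains defines a local triple $\mathbf u_i=(\gamma_i,b_i,w_i)$. The function $\FF_0(\mathbf u_i)$ is bounded, and it is $r^{-\alpha}$ times a smooth function which is $\ls\delta_R$. Therefore it is $\ls\delta_R$ in the local $\mathcal Y$ norm.

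By Proposition~\ref{improve}(a) and Lemma~\ref{compare}, neighboring triples agree up to $\ls\delta_R$. By Lemma~\ref{rep}, they represent $\partial v_1$ to the same accuracy where $r\approx c\ell$. Patch them together by a partition of unity, use $\partial v_1$ itself further from the axis, and cut off outside $B_{3K^2}$. This gives one triple $\mathbf u\in\mathcal X$, of norm $o(1)$, with $\FF_0(\mathbf u)\ls\delta_R$ in $\mathcal Y$ on $B_{R-\eta/8}$ for every $R$.

Let $\chi_R$ be a cut-off supported in that ball and equal to $1$ on $B_{R-\eta/4}$. Use Proposition~\ref{nonlinear}, with $\eta/4$ in place of $\eta$, to solve $\FF_0(\mathbf u_R)=(1-\chi_R)\FF_0(\mathbf u)$. Then $\|\mathbf u_R-\mathbf u\|\ls\delta_R$. If $\gamma_R$ is the first entry of $\mathbf u_R$, then on $\mathcal D_{R-\eta/2}$
\[D\gamma_R=o(1),\qquad D\gamma_{R+\eta}-D\gamma_R\ls\delta_{R+\eta}.\]
By Lemma~\ref{rep} we may form the replacement $V_R$ of $v$ along $\gamma_R$ on $B_{R-\eta}$, with $\tau=C\delta_R^{1/\alpha}$. Comparison with the local models, by Lemma~\ref{compare}, shows that its coefficients are $\ls\delta_R$ for real $y$.

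Let $\bar a_R$ be its reduced coefficients. Fix $e$ and put $f_R(\lambda)=\bar a_R(\lambda e)$. By Proposition~\ref{linear}, $a_\alpha=\cos\alpha\vartheta+o(1)$ on $\mathcal D_{R-2\eta}$. Thus $f_R$ is holomorphic and bounded for $|\lambda|<R-2\eta$. Lemma~\ref{compare} and Proposition~\ref{linear} give
\begin{equation}\label{two}
f_{R+\eta}-f_R\ls\delta_{R+\eta}\ \text{ on this disc},\qquad f_{R+\eta}-f_R\ls\delta_{R+\eta}^{1+c}\ \text{ on its real diameter}.
\end{equation}
As in Proposition~\ref{improve}(b), the replacement along $\gamma_R+h_{V_R}$ shows that
\begin{equation}\label{back}
s(P_i,\ell)\ls\sup_{|y-y_i|\le\ell}|\bar a_R|+\delta_R^{1+c}\qquad\text{if }|y_i|\le R-3\eta.
\end{equation}

\smallskip\emph{Step 2: Cauchy's formula.} Put
\[\zeta(\lambda)=\lambda e^{-\lambda^2/(10K^4)},\qquad W=(\zeta/\zeta(K^2))^M,\qquad S=\sup_R\delta_R/W(R).\]
Suppose $S>1$. Let $|\lambda|=R-3\eta$ and $\theta=|\im\lambda|$. Then $|W(\lambda)|\ge W(R+\eta)e^{M(c\theta^2-C\eta)}$. In the half-disc of radius $R-2\eta$, the diameter has harmonic measure at least $c\eta/(\eta+\theta)$ at $\lambda$. So \eqref{two} gives, for small $\eta$,
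\[\frac{|f_{R+\eta}-f_R|}{S|W|}(\lambda)\le\exp\Bigl(M\Bigl(C\eta+o(1)-c\theta^2-\frac{c\eta}{\eta+\theta}\Bigr)\Bigr)\le e^{-c\eta^{2/3}M}.\]

Let $R$ run through a grid of spacing $\eta$ in $[R_0,2K^2]$. Let $f$ be the function equal to $f_R$ on $\{R-4\eta<|\lambda|<R-3\eta\}$, with the innermost piece continued down to $|\lambda|=R_0/4$. We have just bounded the jumps of $f/W$. On the outermost circle $|f/W|\le e^{-cM}$. On the innermost circle $|W|\ge K^{-3M}$, while $|f|\le C\delta_0^c$ with $c$ absolute, by the two-constants theorem. So $|f/W|\le e^{-M}$ there if $C_0$ is large.

Cauchy's formula represents $f/W$ by its jumps and boundary values. Hence $|f|\le Se^{-c\eta^{2/3}M}|W|$ at distance at least $\eta/3$ from the circles. The grid may be shifted and $e$ is arbitrary. So \eqref{back} gives $s(P_i,\ell)\le\frac12SW(|y_i|)$ for $2R_0\le|y_i|\le K^2$. For larger $|y_i|$ this is trivial, and $\delta_0\le\frac12W(R_0)$. This contradicts the definition of $S$.

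Thus $S\le1$, and $\delta_{20K}\le K^{-M/2}$. The restrictions of $(\gamma_{20K},V_{20K})$ are the required models.
\end{proof}

\section{A priori estimates: propagation of smallness for integer frequency}\label{sec:int}

Let $\alpha\in\mathbb Z$. The gain is now only of order $1/M$, so losses $e^{o(M)}$ cannot be afforded. All exponents $C$ in $M^C$ are absolute. We write $a(H)$ for the coefficients of a function $H$ close to $\varphi$.

\medskip\noindent{\bf Cells.} Suppose we have optimal models on balls $B_{\ell_i}(P_i)$, called \emph{cells}, with small real sizes $s_i$. Suppose that neighboring radii are comparable, that the $P_i$ form a $c\ell_i$-net along the graphs of the models, and that $v=\{\pm v_1\}$ splits outside a much thinner tube. Put $\sigma_i=\ell_i^\alpha s_i$. Let $\sigma_i'$ and $e_i$ be the maxima of $\sigma_j$ and of $\sigma_j/|\log s_j|$ over the cells within distance $C\ell_i$.

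Patch the improved models and $v_1$ into one smooth function $h$, and put $g=\Delta h$. Then $g$ is supported in the cells. By Lemma~\ref{rep} and Proposition~\ref{improve},
\begin{equation}\label{source}
\ell_i^{2+j}|D^jg|\le C_je_i\ \text{ on }B_{4\ell_i}(P_i),\qquad \ell_i^{-n/2}\|\omega(v,h)\|_{L^2(B_{4\ell_i}(P_i))}\le Ce_i .
\end{equation}
Let $H$ be harmonic on $B_{4\ell_i}(P_i)$ and, after rescaling, close to $\varphi$. Put
\[t_i=\ell_i^{-n/2}\|h-H\|_{L^2(B_{4\ell_i}(P_i))},\qquad A_i=\max_\beta\sup_{|y-y_i|\le\ell_i}\ell_i^{|\beta|}|a_\beta(H)(y)|,\]
with $y$ real. Using $H$ as a model, and comparing it with the improved models, we get
\begin{equation}\label{cell}
\sigma_i\le C(A_i+t_i+e_i),\qquad A_i\le C(\sigma_i'+t_i).
\end{equation}

\medskip\noindent{\bf The Carleman kernel.} Let $G$ be the fundamental solution of $\Delta$. Let $G_j(X,X')$ be $G(X-X')$ minus its Taylor terms in $X$ of degree less than $j$. Put $w=\int G_j(\cdot,X')g(X')\,dX'$. For large $j$, with norms in $L^2(|X|^{-n}dX)$,
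\begin{align}
\bigl\||X|^{1/2-j}w\bigr\|&\le Cj^{-1}\bigl\||X|^{5/2-j}g\bigr\|,\label{carl1}\\
\bigl\||X|^{-j}w\bigr\|_{\mathcal A}&\le CTj^{-1}\bigl\||X|^{2-j}g\bigr\|.\label{carl2}
\end{align}
In \eqref{carl2}, $g$ is supported in an annulus $\mathcal A$ of logarithmic width $T\ge1/j$.

To see this, put $\tau=\log(|X|/|X'|)$. On spherical harmonics of degree $l\ge j$, the kernel has modulus $\min(e^{l\tau},e^{-(l+n-2)\tau})/(2l+n-2)$. For $l<j$ it has modulus $(e^{l\tau}-e^{-(l+n-2)\tau})_+/(2l+n-2)$. Multiply by the weight and apply Young's inequality.

\begin{proof}[Proof of Theorem~\ref{prop} for $\alpha\in\mathbb Z$]
Patch the unit-scale models and subtract the Newtonian potential of the Laplacian. This gives a harmonic function $H_0$ on $B_{19K^2}$ within $e^{-cM}$ of those models. Its graph $\Gamma_0$ is holomorphic over $\BB^k_{8K^2}$. After renaming $\eps$, we may assume that $\Gamma_0$ is $\eps$-close to the axis there.

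Let $\rho$ be the intrinsic distance on $\Gamma_0$ from the point above $y=0$, extended to be independent of $x$. The unit speed geodesics $\mathbf c(\lambda)$ from that point are holomorphic for $|\lambda|\le3K^2$, with $|\mathbf c''|+|\mathbf c'''|\le C\eps$.

Take cells of radius $\ell=1/M$ centered on $\Gamma_0\cap B_{18K^2}$, and form $h$ and $g$. Since $s_i\le e^{-cM}$, we have $e_i\le C\sigma_i'/M$. Put
\[H_R=h-G*(g1_{\{\rho<R\}})=H_\infty+G*(g1_{\{\rho\ge R\}}),\]
where $H_\infty$ is harmonic on $B_{17K^2}$ and exponentially close to $H_0$.

\smallskip\emph{Step 1: continuation along geodesics.} Let $\lambda=\lambda_1+i\lambda_2$, and let $P=X+i\Xi$ be within $3\ell$ of $\mathbf c(\lambda)$. Suppose $X'$ is real, within $C\ell$ of $\Gamma_0$, and $(P-X')\cdot(P-X')=0$. Then $|X'-X|=|\Xi|$ and $(X'-X)\cdot\Xi=0$. Also
\[X=\mathbf c(\lambda_1)+O(\eps\lambda_2^2+\ell),\qquad \Xi=\lambda_2\mathbf c'(\lambda_1)+O(\eps|\lambda_2|^3+\ell).\]
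Thus $Y=X'-\mathbf c(\lambda_1)$ satisfies $|Y|=|\lambda_2|+O(\eps\lambda_2^2+\ell)$ and $Y\cdot\mathbf c'(\lambda_1)=O(\eps\lambda_2^2+\ell)$. On $\Gamma_0$, the function $\rho^2$ has gradient $2\lambda_1\mathbf c'(\lambda_1)$ at $\mathbf c(\lambda_1)$, and Hessian $2I+O(\eps)$. Hence
\begin{equation}\label{cone}
\rho(X')^2=|\lambda|^2+O(\eps\lambda_2^2+\ell).
\end{equation}
What matters is that the error is quadratic in $\lambda_2$.

For $R_0\le R\le2K^2$ let $D_R=\{|\lambda|+C_1\eps\lambda_2^2<R-C_1\ell\}$, with $C_1$ large. Let $\lambda\in D_R$, and let $X'\in\operatorname{spt}g$ have $\rho(X')\ge R$. By \eqref{cone}, the quadratic $(P-X')\cdot(P-X')$ has no zero within $3\ell$ of $\mathbf c(\lambda)$. So its modulus is at least $\ell^2$ within $2\ell$ of $\mathbf c(\lambda)$. Therefore $H_R$ continues holomorphically to these points, and stays exponentially close to $H_0$. The function $f_R(\lambda)=a(H_R)(y(\mathbf c(\lambda)))$ is then holomorphic on $D_R$, and there
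\begin{equation}\label{jump}
|f_{R+\ell}-f_R|\le M^C\sup\nolimits_{\{R\le\rho<R+\ell\}}|g| .
\end{equation}
Put $\zeta(\lambda)=\lambda e^{-C_2\eps\lambda^2}$. If $C_2$ is large, then $|\zeta|\ge(1-C\ell)\zeta(R)$ on $\partial D_R$.

\smallskip\emph{Step 2: a bound with polynomial loss.} Let $t=\log\zeta(\rho)$. Choose $\Phi(t)$, vanishing at $\rho=K^2$, with $M\le\Phi'\le2M$ and $-CM\le\Phi''\le-cM$ for $R_0/4\le\rho\le3K^2$. Define
\[S=\sup_P\Bigl(\sum_{|P_i-P|\le M^{-1/2}}\sigma_i^2e^{-2\Phi(t(P_i))}\Bigr)^{1/2},\qquad P\in\Gamma_0,\quad R_0/2\le\rho(P)\le2K^2 .\]
We claim that $S\le1$. Suppose not, and let $P_*$ attain the supremum, with values $\rho_*$ and $t_*$. For $\rho\le2R_0$ we have $\sigma_i\le\delta_0$, while $e^\Phi\ge K^{-5M}$. For $\rho\ge K^2$ we have $\Phi\ge0$. So $3R_0/2\le\rho_*\le K^2+1$ if $C_0$ is large. Put
\[j=\lfloor\Phi'(t_*)\rfloor,\qquad W(\lambda)=Se^{\Phi(t_*)}\bigl(\zeta(\lambda)/\zeta(\rho_*)\bigr)^j.\]
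By concavity,
\begin{equation}\label{concave}
Se^{\Phi(t)}\le CW(\rho)e^{-cM(t-t_*)^2}.
\end{equation}

Apply Cauchy's formula as in Section~\ref{sec:half} to the functions $f_R/W$, with contours $\partial D_R$ and a grid of spacing $\ell$ in $[R_0,3K^2/2]$. The jumps are at most $M^C$, by \eqref{source}, \eqref{jump} and \eqref{concave}. The outer boundary values are bounded. So are those on $|\lambda|=R_0/4$, by the two-constants theorem, because the innermost $f_R$ is at most $M^C\delta_0$ on the real axis. We conclude that, for every geodesic,
\begin{equation}\label{polyloss}
|f_R(\lambda)|\le M^C|W(\lambda)|
\end{equation}
whenever $\lambda$ is near $\rho_*$, for some $R$ with $\lambda\in D_R$ and $\operatorname{dist}(\lambda,\partial D_R)\le C\ell$.

\smallskip\emph{Step 3: removal of the nearby sources.} Put $\ell_1=(\log M/M)^{1/2}$ and $B_*=B_{L\ell_1}(P_*)$. We shall fix $L$ large, and then take $\eps L^2$ small. Choose $X_c$ on the tangent line of the geodesic at $P_*$ so that $\log|X-X_c|$ and $t$ have the same gradient along $\Gamma_0$ at $P_*$. Then $d=|P_*-X_c|=\rho_*+O(\eps)$. On the cells in $B_*$,
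\begin{equation}\label{weights}
|X-X_c|/d=(1+O(\iota))\,\zeta(\rho(X))/\zeta(\rho_*),\qquad\iota=\eps L^2\ell_1^2+\ell.
\end{equation}
Note that $(1+C\iota)^j\le CM^{C\eps L^2}\le CM^{1/100}$.

Let $w$ be the $G_j$-potential of $g1_{B_*}$, with origin at $X_c$, and put $H=h-w$. Then $H$ is harmonic in $B_*$ and exponentially close to $H_0$. The cells in $B_*$ are covered by $C_L(\log M)^{k/2}$ of the balls that define $S$. We use \eqref{source}, the bound $e_i\le C\sigma_i'/M$, and \eqref{carl2} with $T=CL\ell_1$. Summing over the cells in $\frac12B_*$, we get
\begin{equation}\label{small}
\Bigl(\sum\frac{t_i^2+e_i^2}{W(\rho(P_i))^2}\Bigr)^{1/2}\le C_L\,\ell_1M^{1/50}(\log M)^{C}\le M^{-1/3}.
\end{equation}

We next show that \eqref{polyloss} also holds for $a(H)$, at points $\mathbf c(\lambda)$ within $L\ell_1/5$ of $P_*$. The vector $\mathbf c'(\lambda_1)$ is parallel to $\mathbf c(\lambda_1)-X_c$ up to $O(\eps L\ell_1)$. So each $P$ within $\ell$ of $\mathbf c(\lambda)$ satisfies
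\[P-X_c=\bigl(|\mathbf c(\lambda_1)-X_c|+i\lambda_2\bigr)e+O(\iota)\]
for a real unit vector $e$. By \eqref{poly} and \eqref{weights}, the Taylor term of degree $l$ of $G(P-X')$ is at most $C(1+l)^C(\varrho/|X'-X_c|)^l$, where $\varrho=(1+C\iota)\,d\,|\zeta(\lambda)|/\zeta(\rho_*)$. Now $H-H_R$ is an integral of $g$ over three sets.
\begin{itemize}
\item For $X'\notin B_*$ with $\rho<R$, the kernel is $G$. It is at most $M^C$, and $|g|\le M^C|W(\lambda)|$.
\item For $X'\in B_*$ with $\rho<R$, the kernel is the Taylor polynomial $G-G_j$. Here $|X'-X_c|\le\varrho$, so it is at most $M^C(\varrho/|X'-X_c|)^j$.
\item For $X'\in B_*$ with $\rho\ge R$, the kernel is $-G_j$, and it obeys the same bound. If $|X'-X_c|\ge(1+\ell)\varrho$, we sum the tail of the series. Otherwise we estimate $G$ by Step 1 and the polynomial as before.
\end{itemize}
With \eqref{concave} and \eqref{weights}, these bounds give $|H-H_R|(P)\le M^C|W(\lambda)|$. Hence
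\begin{equation}\label{polyloss2}
|a(H)(y(\mathbf c(\lambda)))|\le M^C|W(\lambda)|,
\end{equation}
with an exponent independent of $L$.

\smallskip\emph{Step 4: removal of the loss.} For each cell with $|P_i-P_*|\le M^{-1/2}$, choose a component $\beta_i$ and a point $\mathbf c_i(\rho_i)\in\Gamma_0$ whose $y$-coordinate realizes $A_i$. Consider the $\ell^2$-valued holomorphic function
\[F(\lambda)=\Bigl(\ell^{|\beta_i|}\,\frac{a_{\beta_i}(H)\bigl(y(\mathbf c_i(\rho_i+\lambda))\bigr)}{W(\rho_i+\lambda)}\Bigr)_i,\qquad|\lambda|<L\ell_1/10.\]
By \eqref{polyloss2}, $\|F\|\le M^C$. For real $\lambda$, the points $\mathbf c_i(\rho_i+\lambda)$ lie in a ball of radius $CM^{-1/2}$, with boundedly many in each cell. So \eqref{cell}, \eqref{concave} and \eqref{small} give $\|F(\lambda)\|\le CM^{-1/3}$ for real $\lambda$ with $|\lambda|\ge C_3\ell_1$. Here $C_3$ is independent of $L$.

In the disc slit along these two segments, the circle has harmonic measure $O(C_3/L)$ at $0$. For large $L$, the two-constants theorem therefore gives $\|F(0)\|\le M^{-1/4}$. On the cells in question $W\approx Se^\Phi$. So the first inequality in \eqref{cell}, with \eqref{small}, yields $1\le CM^{-1/4}$. This contradiction shows that $S\le1$.

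Thus $\sigma_i\le K^{-M/2}$ for $\rho\le20K$. By \eqref{source} and \eqref{cell}, the restrictions of $H_{19K}$ are the required models.
\end{proof}

\section{Unique continuation at points of infinite order}

In this section we assume the hypotheses of Theorem~\ref{ucp}, and put $f(\rho)=-\log s(0,\rho)$. Restriction of models, and the fact that $f(\rho)/|\log\rho|\to\infty$, show that $f(\rho')\ge f(\rho)/2$ when $\rho'\le\rho$ and $\rho$ is small.

\begin{lemma}\label{slow}
Suppose $0$ is not regular. Then for each $K\ge K_0$ we have $f(\rho/K)\le Cf(\rho)<\infty$ for all sufficiently small $\rho$, with $C$ absolute. In particular $f(\rho)\le\rho^{-o(1)}$.
\end{lemma}
\begin{proof}
Put $A'=4(2C_0)^{30K}$ and $A=100C_0^2A'$, and fix $\theta\ll K^{-2}$. After rescaling, $v$ has a model of arbitrarily small flatness and real size on a large ball. Let $X_0(y)$ be the point above $y$ on its graph. Put $\ell_j=\theta^j$ and $\rho_j=1+2^{-j}$. Let $X_{j+1}(y)$ be the point above $y$ on the graph of an optimal model on $B_{\ell_j}(X_j(y))$. For $y=0$ we take $X_j(0)=0$ instead, as Lemma~\ref{rep} permits. Define
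\[f_j=-\log\sup_{|y|\le\rho_j}s(X_j(y),\ell_j),\]
and continue as long as $f_{j+1}\ge2f_j$. By Remark~\ref{track}, the flatness stays as small as we wish. By Proposition~\ref{improve}(a), neighboring points $X_{j+1}(y)$ lie very close to a common graph.

Suppose the process never stops. Then $X_j(y)$ converges to a point $(\gamma(y),y)$ about which $v$ is close to $\varphi$ at all scales. So the frequency there is $\alpha$. By Lemma~\ref{rep}, these are all the points of $\KK$ near $0$. Successive holomorphic graphs differ by $O(\ell_j^p)$ for every $p$, so $\gamma$ is smooth.

If $\alpha\in\mathbb Z$, then $v$ splits off the graph of $\gamma$, and hence across it. So $\KK$ is the analytic graph of a model of type (I). If $\alpha\notin\mathbb Z$, then $(\gamma,v_1)$ is a pair with $a_\nu=0$ for $\nu<\alpha$. After a further rescaling, $\partial v_1$ defines a small triple with $\FF_0=0$ on a ball, as in Section~\ref{sec:half}. So $\gamma$ is analytic, by Proposition~\ref{nonlinear}. In both cases $0$ is regular, contrary to assumption.

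Let $j$ be the first index with $f_{j+1}<2f_j$. Put $\ell=\ell_{j+1}$ and
\[F(\rho)=-\log\sup_{|y|\le\rho}s(X_{j+1}(y),\ell).\]
This function is non-increasing. We have $F(\rho_j)\ge f_j/2$, $F(\rho_{j+1})\le2f_j$ and $\rho_j-\rho_{j+1}\ge20K^2\ell$. For $\rho\le\rho_{j+1}$ we claim that
\[F(\rho)\le A'F(\rho+20K^2\ell)<\infty\quad\Longrightarrow\quad F((\rho-K\ell)_+)\le2C_0F(\rho).\]
Otherwise, apply Theorem~\ref{prop} at scale $\ell$, with $N=2F(\rho)$, about each center with $|y|\le(\rho-K\ell)_+$. It gives $F(\rho)\ge2F(\rho)$, which is absurd.

Start from $\rho_{j+1}$ and move inward in steps of $K\ell$. By the choice of $A'$, the hypothesis of the claim is reproduced at each step. We arrive at $f(\ell)=F(0)\le A'F(20K^2\ell)<\infty$.

We now show by induction that $f(\ell K^{-i-1})\le2C_0f(\ell K^{-i})$ for all $i\ge0$. If this fails at $i$, apply Theorem~\ref{prop} at scale $\ell K^{-i-1}$ with $N=2f(\ell K^{-i})$. Its hypothesis on the outer region follows by restriction: for $i\le1$ from the models that define $F$, and for $i\ge2$ from a model on $B_{\ell K^{2-i}}(0)$. Its conclusion is $f(\ell K^{-i})\ge N$, again absurd. The lemma follows, with $C=16C_0^2$.
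\end{proof}

\begin{proof}[Proof of Theorem~\ref{ucp}]
Suppose $0$ is not regular. If $\alpha\notin\mathbb Z$, Lemma~\ref{slow} contradicts $f(\rho)\ge\rho^{-c}$. So let $\alpha\in\mathbb Z$.

By Proposition~\ref{improve}(a), optimal models on $B_\rho$ and $B_{2\rho}$ differ by $O(\rho^p)$ on $\BB_{c\rho}$, for every $p$. So they equal $\varphi+O(\rho^{\alpha+1})$ there. Fix a large absolute $p$, and let $N$ be a large integer. In $B_{2N^{-p}}$ take cells of radii $\ell_i=|P_i|/N$, centered on the graphs of these models, and form $h$ and $g$. Then $h$ is smooth at $0$, and $g$ and $a(h)$ vanish there to infinite order. Define $\eps$ by
\[\Bigl(\sum_{|P_i|\le N^{-p}}\sigma_i^2|P_i|^{-2N-1}\Bigr)^{1/2}=\eps^{\alpha+1/2-N}.\]
Thus $\sigma_i\le\eps^{\alpha+1}(|P_i|/\eps)^{N+1/2}$. Let $\rho=\min(\eps,N^{-p})$ and fix a large $K$. Using $h-G*(g1_{B_{\rho/K}})$ as a model, we get, for large $N$,
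\[f\bigl(\rho/(10K)\bigr)\ge\tfrac12N\log K.\]
Since $f(\rho)\le\rho^{-o(1)}$, this forces $\eps<N^{-p}/10$. Since $K$ is arbitrary, Lemma~\ref{slow} also gives $f(C\eps)/N\to\infty$. Hence $e_i=o(1/N)\,\sigma_i'$ on the cells in $B_{2\eps}$.

Rescale $B_\eps$ to $B_1$, and write $\|\sigma\|^2=\sum\sigma_i^2|P_i|^{-2N-1}$. Then $\|\sigma\|=\eps$. By the vanishing to infinite order, the cells with $|P_i|\ge1-10/N$ contribute at most $N^C\eps^3$. From now on we sum over the remaining cells.

Let $w$ be the $G_{N+1}$-potential of $g1_{B_1}$, and put $H=h-w$. By \eqref{source} and \eqref{carl1},
\begin{equation}\label{last}
\|t\|+\|e\|=o(\eps).
\end{equation}
The function $H$ is harmonic in $B_1$, has the same $N$-jet at $0$ as $h$, and satisfies $\|H-\varphi\|_{L^2(B_1)}\le C\eps$. Write $H=\varphi+\sum_{l>\alpha}H_l$ in homogeneous parts. Up to a polynomial of degree $N$, $H$ equals $h-G*(g1_{B_1})$. On $B_1$, this last function is within $N^C\eps^3$ of a model which is $\varphi+O(\eps)$ on $\BB_4$. So on the unit sphere
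\[|H_l|\le l^C\eps\ \text{ for all }l,\qquad|H_l|\le l^C\bigl(N^C\eps^3+2^{-l}\eps\bigr)\ \text{ for }l>N.\]

By \eqref{poly}, on each disc $\{\lambda e:|\lambda|\le1-5/N\}$ we have
\[a_\beta(H)=\sum\nolimits_lL_\beta H_l+O(N^C\eps^2),\]
where $L_\beta$ is the linearization of $a_\beta$ at $\varphi$. The term $L_\beta H_l$ is homogeneous of degree $l-|\beta|$. Since $a(h)$ is flat at $0$ and $H-h=O(|X|^{N+1})$, the left side has no Taylor terms of degree at most $N-|\beta|$. Discard those terms on the right, and use Cauchy's estimates for the remainder. This gives
\[A_i\le N^C(\eps^2+2^{-N}\eps)|P_i|^{N+1}.\]
Hence $\|A\|=o(\eps)$ if $p$ is large. Now \eqref{cell} and \eqref{last} give $\eps=o(\eps)$, a contradiction.
\end{proof}

\section{Asymptotic decay near thick sets of high frequency}

\begin{lemma}\label{vanish}
There are absolute $\eps_1,c>0$ with the following property. Suppose $\alpha\le\NN_v(0)\le N(0,1)\le\alpha+\eps_1$. Consider a model on $B_1$ with flatness at most $\eps_0/2$ and size at most $q\le\eps_1$. Then the improved model satisfies $|a(0)|\le\gain(q)^cq$.
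\end{lemma}
\begin{proof}
For an improved model define
\[\Lambda(\theta)=\sum_{\nu+l<\alpha}\theta^{\nu+l-\alpha}|D_y^la_\nu(0)|,\]
where $a_\nu$ stands for the coefficients of order $\nu$. Note that $\Lambda(\theta)\ge\Lambda(1)/\theta$. Let $\theta=\gain(q)^\kappa$, with $\kappa$ absolute and so small that all factors $\theta^{-C}$ below are at most $\gain(q)^{-1/4}$. It suffices to exclude
\begin{equation}\label{unstable}
\Lambda(\theta)\ge\theta^{-1/2}q.
\end{equation}

Assume \eqref{unstable}. All derivatives of $a$ are $\ls q$. So by Taylor's formula, the restriction of the improved model to $B_\theta$ has size $\ls\Lambda(\theta)$. Its error is at most $\gain(q)^{1/2}q$. Let $q'$ be the larger of its size and $\Lambda(\theta)$, so that $2q\le q'\le\theta^{-C}q$. Improve this model again. By Proposition~\ref{improve}(a), the new quantity $\Lambda'$ satisfies $\Lambda'(1)\ge\Lambda(\theta)/2$. Hence $q'\ls\Lambda'(1)$, and \eqref{unstable} holds for $\Lambda'$, $q'$ and $\theta'=\gain(q')^\kappa$.

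This step can be repeated while $q\le\eps_2$, for a small absolute $\eps_2$. The sizes grow geometrically, so the flatness remains below $\eps_0$. At the last step, $q$ and $\theta$ are bounded below in terms of $\eps_2$. Rescale that step to $B_1$. By (F1) and (F2), $\theta^{-\alpha}v(\theta\,\cdot)$ is as close to $v$ as we wish, if $\eps_1$ is small enough. So the rescaled restriction to $B_\theta$ is also a model for $v$ on $B_{c_0}$, with error at most $C\gain(q)^{1/2}q$. Comparing it with the improved model gives $|\Lambda(\theta)-\Lambda(1)|\le q$. This contradicts \eqref{unstable}, because $\Lambda(1)\le\theta\Lambda(\theta)$.
\end{proof}

The next lemma is a known form of propagation of smallness; compare \cite{Mal}.

\begin{lemma}\label{remez}
Let $\mathfrak m$ be a probability measure on $B_1^k$ with $\mathfrak m(B_\rho(y))\le C\rho^d$ for all $y,\rho$, where $d>k-1$. Let $F$ be holomorphic on $\BB_{10}^k$, with $|F|\le1$ there and $|F|\le\delta$ on $\operatorname{spt}\mathfrak m$. Then $|F|\le C\delta^c$ on $\BB_1^k$.
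\end{lemma}
\begin{proof}
Fix $d_1\in(k-1,d)$. The $d_1$-energy of $\mathfrak m$ is bounded. The slicing theorem \cite[Chapter 10]{Mat} gives a direction in which $\mathfrak m$ disintegrates into measures on parallel lines, whose masses have integral $1$ and whose $(d_1-k+1)$-energies have bounded integral. (For $k=1$ no slicing is needed.) So for a set of lines of measure at least $c$, the slice of $\operatorname{spt}\mathfrak m$ has logarithmic capacity at least $c$. On each such line the two-constants theorem gives $|F|\le\delta^c$ inside $B_2^k$. We now have a set of positive Lebesgue measure, bounded below. Repeating the one-variable argument in each coordinate, with Fubini's theorem, gives the bound on a small complex ball. The three-ball inequality finishes the proof.
\end{proof}

\begin{lemma}\label{decay}
Let $k-1<d\le k$. There are $L=2^m$ and $c>0$ such that the following holds for small $q$. Suppose $0\in\KK$, and $v$ has a model on $B_1$ with flatness at most $\eps_0/2$ and size at most $q$. Let $E\subset B_{\sqrt n/L}$ be compact with $\mathcal H^d_\infty(E)\ge c(n)L^{-d}$. Suppose $\alpha\le\NN_v(X)\le N(X,1/2)\le\alpha+\eps_1$ for $X\in E$. Then the restriction of the improved model to $B_{1/L}$ has size at most $\gain(q)^cq$.
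\end{lemma}
\begin{proof}
Let $a$ denote the improved coefficients. Apply Lemma~\ref{vanish} on $B_{1/2}(X)$ for $X\in E$, and then Proposition~\ref{improve}(a). We find $|a|\le\gain(q)^cq$ on the projection of $E$ to $\R^k$. Since $Da\ls q$, a bound of the same form holds on the $\tau$-neighborhood of the projection, where $\tau=q^{1/\alpha}$.

The set $E$ lies within $C\tau$ of a Lipschitz graph. So a Frostman measure on $E$, projected to $\R^k$ and mollified at scale $\tau$, satisfies the hypothesis of Lemma~\ref{remez} after rescaling. The constants do not depend on $L$.

On $\BB^k_{10\sqrt n/L}$ we have $|a|\le Cq$ if $\alpha\in\mathbb Z$. If $\alpha\notin\mathbb Z$ we have $|a|\le Cq^{1-C/L}$ there, by Proposition~\ref{linear} and the two-constants theorem. For large $L$, Lemma~\ref{remez} gives $|a|\le\gain(q)^cq$ on $\BB^k_{1/L}$ in both cases, with a smaller $c$. The error is $\ls\gain(q)q$. The factor $L^C$ from the restriction is absorbed when $q$ is small.
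\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose the theorem is false. By (F3) there are $\alpha$ and $k-1<d<d'<k$ such that $\mathcal S_v\cap\{\NN_v=\alpha\}$ has positive $\mathcal H^{d'}$ measure. Let $E=\mathcal S_v\cap\{\NN_v\ge\alpha\}$, which is relatively closed. We compute Hausdorff contents with dyadic cubes, and put
\[\mathfrak d(Q)=\mathcal H_\infty^{d'}(E\cap Q)/\ell(Q)^{d'}\le1 .\]
By the upper density theorem, there are a point of frequency $\alpha$ and arbitrarily small cubes $Q_0$, within $C\ell(Q_0)$ of it, with $\mathfrak d(Q_0)\ge c$. A blow-up along these scales has frequency at least $\alpha$ on a set of positive $\mathcal H^{d'}$ measure. By (F3) it is a cylinder. After rotating and normalizing, we may therefore choose $Q_0$ so that the following holds for all $X\in E\cap\bar Q_0$. The function $\varphi$ gives a model of arbitrarily small size on $B_{L\ell(Q_0)}(X)$, and $N(X,L\ell(Q_0))\le\alpha+\eps_1$.

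Call $Q$ \emph{thick} if $\mathcal H^d_\infty(E\cap Q)\ge\ell(Q)^d/2$. Starting from $Q_0$, we descend as follows.
\begin{itemize}
\item From a thick cube $Q$, pass to a child $Q'$ with $\mathfrak d(Q')\ge2^{-n}\mathfrak d(Q)$.
\item If $Q$ is not thick, cover $E\cap Q$ by subcubes with $\sum\ell(Q_i)^d\le\ell(Q)^d/2$. By subadditivity one of them satisfies $\mathfrak d(Q_i)\ge(\ell(Q)/\ell(Q_i))^{d'-d}\mathfrak d(Q)$. Pass to it.
\end{itemize}
Since $\mathfrak d\le1$, for every $j$ at least $cj-C$ of the first $j$ generations along this path are thick. The cubes shrink to a point $X_*\in E$.

We construct models of sizes $q_j$ on the balls $B_{2^{-j}L\ell(Q_0)}(X_*)$. Restriction always gives $q_{j+1}\le Cq_j$. At a thick generation, Lemma~\ref{decay} gives $q_{j+m}\le\gain(q_j)^cq_j$, and we resume from generation $j+m$. This happens at least $c'j-C$ times before generation $j$. If $q_0$ is small enough, induction shows that $q_j\le C2^{-j}q_0$, and that the flatness stays below $\eps_0/2$. Since $\gain(q_j)\to0$, the $q_j$ then decay faster than any geometric sequence. If $\alpha\notin\mathbb Z$, each thick step multiplies $|\log q_j|$ by at least $1+c$, so $|\log q_j|\ge e^{cj}$.

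Successive models differ by $O(q_j^c)$. So the rescalings of $v$ at $X_*$ converge to a cylinder near $\varphi$. Rotate and normalize once more, so that this cylinder is $\varphi$. In the new coordinates the same functions $V$ give models, on slightly smaller balls, of real size $O(q_j^c)$. Indeed they satisfy $|V|\le C(r^\alpha+q_j)$ and have uniformly smooth expansions. Theorem~\ref{ucp} now shows that $X_*$ is regular. This contradicts $X_*\in\mathcal S_v$.
\end{proof}

\begin{proof}[Proof of Theorems A and B of the introduction]
We may assume that $\Omega$ is connected and $v\not\equiv0$. We have $\mathcal B_u=\mathcal B_v$, and each component $v^i$ is a real-valued symmetric $C^{1,\mu}$ harmonic function \cite[Sections 2, 3]{KW}.

If $v^i\not\equiv0$, then $\mathcal B_{v^i}=\mathcal B_v$. One inclusion is clear. For the other, suppose $v^i=\{\pm H\}$ on a ball. Off $\{H=0,\,DH=0\}$, select the sheet of $v$ whose $i$-th component is $H$. It is bounded and harmonic, so it extends across this analytic set of codimension at least two.

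Put $\mathcal J_u=\mathcal B_u\cap\bigcup_{v^i\not\equiv0}\mathcal S_{v^i}$. This set is relatively closed, and has dimension at most $n-3$ by Theorem~\ref{main}. Let $Z\in\mathcal B_u\setminus\mathcal J_u$. Near $Z$, the set $\KK$ of each non-zero component is an analytic submanifold. The component must change sign around it, since otherwise it would split. So this submanifold coincides with $\mathcal B_u$ near $Z$. By Lemma~\ref{smooth}, the constant frequencies of the components are half-integers. Their minimum is $\alpha=\NN_v$. This proves Theorem A.

Choose coordinates at $Z$ in which $\gamma(y)=O(|y|^2)$. The coefficients $a_\nu$ of $v$ vanish for $\nu<\alpha$. The function $r^\alpha a_\alpha(\vartheta,0)$ is non-zero and harmonic, so it equals $\re(cz^\alpha)$. Lemma~\ref{smooth} gives the expansion in Theorem B. Branch points of integer frequency lie in $\mathcal J_u$.
\end{proof}

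\begin{proof}[Proof of Theorem C of the introduction]
A solution $U\not\equiv0$ is $C^{1,1/2}$ on each side of $\Pi=\{x_n=0\}$ \cite{AC}. By even or odd reflection, $v=\{\pm U\}$ splits into harmonic functions near each point outside $\KK$. So it is a two-valued $C^{1,1/2}$ harmonic function, with the same frequency as $U$. The free boundary lies in $\KK$. By Theorem~\ref{main}, it suffices to examine it near a regular point $Z$.

If the frequency at $Z$ is a half-integer, then $\KK$ consists of branch points near $Z$. So it coincides there with the free boundary.

Otherwise $v=\{\pm H\}$ near $Z$, with $H$ harmonic and either odd or even in $x_n$. If $H$ is odd, then $U=0$ on $\Pi$ and there is no free boundary near $Z$. If $H$ is even, we may take $U=H$, and the free boundary is $\KK\cap\Pi$. Locally this is either all of $\KK$ or an analytic set of dimension at most $n-3$. In the first case the blow-up is an even harmonic polynomial in two variables which is non-negative on $\Pi$, so its degree is even.

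Thus, outside a set of dimension at most $n-3$, every free boundary point has a neighborhood in which the free boundary is an analytic $(n-2)$-dimensional submanifold whose frequency is constant and not an odd integer. The set of points with such a neighborhood is relatively open.
\end{proof}

\end{document}
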